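\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,a4wide,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathcal M}\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}\newcommand{\cN}{\mathcal N}
\newcommand{\cJ}{\mathcal J}\newcommand{\cI}{\mathcal I}
\newcommand{\cH}{\mathcal H}\newcommand{\bE}{\mathbb E}
\newcommand{\DD}{\mathbb D\partial}\newcommand{\Fl}{\mathrm{Fl}}
\DeclareMathOperator{\ch}{ch}\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Gr}{Gr}

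\begin{document}

\title[Harmonic cell decompositions and boundary spheres]{Harmonic cell decompositions and boundary spheres of character varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\M$ be a generic $GL_n(\C)$-character variety of a punctured Riemann surface, of dimension $d$, and let $r$ be the greatest common divisor of the eigenvalue multiplicities. When one local monodromy is regular, Su proved that the dual boundary complex of $\M$ is a homotopy sphere, by cutting $\M$ into pieces stably isomorphic to $(\C^\times)^{d-2b}\times\C^b$.

We prove that whenever $r=1$, the variety $\M$ decomposes into pieces \emph{isomorphic} to $(\C^\times)^{d-2b}\times\C^b$. The pieces come from harmonic maps to a building. For $d>2$ the condition $r=1$ is also necessary, because the fundamental class of the boundary sphere is divisible by $r$ in $H^d_c(\M;\Z)$. This divisibility disproves Su's conjecture that the integral weight cohomology of every generic character variety is torsion-free.
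\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Fix a closed Riemann surface $\Sigma$ of genus $g$ and a set of punctures $\sigma=\{q_1,\dots,q_k\}$, with $k\ge1$ and $2g+k\ge3$. Prescribe at $q_i$ a semisimple conjugacy class in $GL_n(\C)$, with eigenvalue multiplicities $\mu_{i1},\mu_{i2},\dots$. For generic eigenvalues (Section \ref{ss:generic}), the local systems with these monodromies form a smooth affine variety $\M$. We assume that it is nonempty, of dimension $d>0$, and we put
\[
r:=\gcd_{i,j}\mu_{ij}.
\]
The variety is \emph{very generic} if one of the classes has $n$ distinct eigenvalues. In that case $r=1$.

Write $\DD\M$ for the dual complex of the boundary in a simple normal crossing compactification of $\M$. The following is part of the geometric P=W conjecture.

\begin{conjecture}[\cite{KNPS15,Sim16}]\label{c:sphere}
$\DD\M$ has the homotopy type of $S^{d-1}$.
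\end{conjecture}

T.~Su proved this for very generic $\M$ \cite[Thm.~3.10]{Su23}. P.~Huang and Su have since proved it for all generic $\M$, along with the full geometric P=W conjecture \cite[Thm.~A, Cor.~11.3]{HS26a}; see also \cite{HS26b}. We study two refinements that \cite{Su23} leaves open.

The first is the algebraic statement behind the sphere. By a \emph{cell decomposition} of $\M$ we mean a finite partition into locally closed subvarieties
\[
Z_1,Z_2,\dots,\qquad Z_\alpha\cong(\C^\times)^{d-2b_\alpha}\times\C^{b_\alpha},
\]
which is \emph{admissible}, in the sense that each $Z_1\cup\dots\cup Z_\alpha$ is closed. Its existence implies Conjecture \ref{c:sphere} by a lemma of Simpson.

\begin{question}[{cf.\ \cite[\S1.4]{Mel}, \cite[Rmk.~2.11]{Su23}}]\label{q:cells}
Does $\M$ have a cell decomposition?
\end{question}

For very generic $\M$, A.~Mellit decomposed a vector bundle over $\M$ \cite{Mel}. Su then decomposed $\M$ itself into \emph{stable cells}, that is, pieces which take the required form after multiplication by an affine space \cite[Thm.~2.10]{Su23}. Removing that factor is a cancellation problem, and the factor is still present in the recent account \cite[\S1.4]{Su26}.

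The second refinement is integral. The reduced cohomology of $\DD\M$ is the row $b=0$ of the weight cohomology $H^{a,b}_{W,c}(\M;\Z)$ of Gillet and Soul\'e \cite{GS96}, and there is an edge map
\[
\cl:\widetilde H^{d-1}(\DD\M;\Z)\longrightarrow H^d_c(\M;\Z).
\]

\begin{conjecture}[{\cite[\S3.3]{Su23}}]\label{c:torsion}
For every generic $\M$, all the groups $H^{a,b}_{W,c}(\M;\Z)$ are torsion-free.
\end{conjecture}

\subsection*{Results}

Our first result removes the stabilization, under a weaker hypothesis than that of \cite{Su23}.

\begin{theorem}\label{t:cells}
If $r=1$, and in particular if $\M$ is very generic, then $\M$ has a cell decomposition.
\end{theorem}

Our second result locates the boundary sphere in the integral cohomology of $\M$.

\begin{theorem}\label{t:sphere}
\begin{enumerate}
\item If $r=1$, then $\DD\M\sim S^{d-1}$, and $\cl$ sends the fundamental class to a primitive element.
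\item If $r>1$ and $d>2$, then the image of $\cl$ is nonzero and is contained in $r\cdot H^d_c(\M;\Z)$.
\end{enumerate}
\end{theorem}

The homotopy equivalence in (1) is known by \cite{HS26a}; what is new is the behaviour of $\cl$. It shows that Theorem \ref{t:cells} is optimal.

\begin{corollary}\label{c:sharp}
Let $d>2$. Then $\M$ has a cell decomposition if and only if $r=1$. If $r>1$, there is no admissible decomposition even into stable cells, and $H^{*,*}_{W,c}(\M;\Z)$ has $p$-torsion for every prime $p\mid r$. In particular, Conjecture \ref{c:torsion} is false.
\end{corollary}

The restriction $d>2$ is needed: for $g=k=1$ and central monodromy, one has $r=n$ and $\M\cong(\C^\times)^2$ \cite{HRV08}.

To prove Theorem \ref{t:cells} we construct a new decomposition. Each local system $V\in\M$ carries a unique harmonic family of real filtrations with prescribed logarithmic growth at the punctures. Its jumps are the values of a harmonic function on a branched cover $S\to\Sigma$, and we sort the local systems according to this function. After a perturbation, each piece maps to the torus $H^1(S;\C^\times)$, with fibres governed by a sheaf of nilpotent algebras. The maximum principle kills both $H^0$ and $H^2$ of the graded pieces of this sheaf. The piece is therefore a tower of vector bundles over the torus, and there is nothing to cancel.

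Several ingredients are borrowed. Harmonic maps to buildings go back to \cite{GrS92}; their spectral covers appear in \cite{Eys04}, and they are used to study character varieties at infinity in \cite{KNPS15}. Our building is that of the trivial valuation, and in rank two the construction is a variant of Strebel's differentials. The configurations of flags that arise are those of Legendrian weaves \cite{TZ18,CZ22}, and our filtration by ideals imitates the action filtration of \cite{Che02}. Mellit already described the tori in his cells by rank one local systems on a surface. Theorem \ref{t:sphere}(2) uses Markman's method for finding integral generators \cite{Mar02,Mar07}.

\subsection*{Organization}

Section \ref{s:setup} introduces harmonic filtrations. Theorem \ref{t:cells} is proved in Section \ref{s:cells}. Theorem \ref{t:sphere} and Corollary \ref{c:sharp} are proved in Section \ref{s:dual}, using generators for $H^*(\M;\Z)$ obtained in Appendix \ref{s:app}.

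\section{Setup}\label{s:setup}

\subsection{Generic character varieties}\label{ss:generic}

Let $C_i\in GL_n(\C)$ be diagonal, with distinct eigenvalues $\lambda_{ij}$ of multiplicities $\mu_{ij}$. \emph{Generic} means that $\prod\lambda_{ij}^{\mu_{ij}}=1$, while $\prod\lambda_{ij}^{m_{ij}}\ne1$ whenever $0\le m_{ij}\le\mu_{ij}$ and all the sums $\sum_jm_{ij}$ equal one integer strictly between $0$ and $n$. Every local system with these local monodromies is then irreducible. Put
\[
M_B=\Big\{(A_l,B_l,x_i)\in GL_n(\C)^{2g+k}:\ \prod_l[A_l,B_l]\prod_ix_iC_ix_i^{-1}=1\Big\}.
\]
By \cite{HLRV11,HLRV13}, $M_B$ is a principal bundle over $\M$, and $\M$ is smooth, connected and affine, of dimension
\begin{equation}\label{e:dim}
d=2+n^2(2g-2)+\sum_i\Big(n^2-\sum_j\mu_{ij}^2\Big).
\end{equation}

Choose disjoint coordinate discs $|z|\le1$ around the punctures, and write $z=\exp(-t+\sqrt{-1}\,\theta)$. Let $\Sigma_T$ be the complement of the discs $\{t>T\}$. Near $q_i$, a local system $V\in\M$ is the direct sum of the eigenspaces $V_{ij}$ of its monodromy.

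\subsection{Harmonic filtrations}

Let $V$ be an $n$-dimensional vector space over a field $K$. A \emph{filtration} is a function $u:V\setminus0\to\R$ of the form
\[
u\Big(\sum c_ae_a\Big)=\max\{f_a:c_a\neq0\}
\]
for some basis $(e_a)$, which is said to \emph{split} $u$. We put $u(0)=-\infty$. The numbers $f_1\le\dots\le f_n$ are the \emph{heights} of $u$. The dual filtration $u^*(\xi)=-\min\{u(v):\xi(v)\ne0\}$ is split by the dual basis, with heights $-f_a$.

Any two filtrations are split by a common basis. The filtrations form a complete Euclidean building, the product of $\R$ with the cone over the Tits building; an apartment consists of those split by one basis. Put
\[
\delta(u,u')=\max_{v\ne0}\big(u(v)-u'(v)\big),\qquad |u-u'|=\max\big(\delta(u,u'),\delta(u',u)\big).
\]
The second expression is a metric equivalent to that of the building. If $(e_a)$ splits $u'$, then
\begin{equation}\label{e:delta}
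\delta(u,u')=\max_a\big(u(e_a)-u'(e_a)\big).
\end{equation}
Where $f_a<f_{a+1}$, the subspace $\{u\le f_a\}$ is a locally constant function of $u$.

A filtration of a local system on a Riemann surface is a continuous family $u=(u_x)$ of filtrations of its fibres. Locally it is a map to the building, so it has an energy in the sense of \cite{KS93}. We use the following results.

\begin{theorem}\label{t:analysis}
Let $\Omega$ be a compact connected Riemann surface with nonempty smooth boundary, and let $V$ be a local system of $K$-vector spaces of rank $n$ on $\Omega$.
\begin{enumerate}
\item Every Lipschitz filtration on $\partial\Omega$ extends to an energy minimizer which is continuous on $\Omega$ \cite{KS93,Ser94}.
\item A minimizer is Lipschitz on each compact subset of the interior. The constant depends only on that subset, on $\Omega$ and $n$, and on a bound for the heights \cite{KS93}.
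\item In the interior, outside a closed set of Hausdorff dimension $0$, a minimizer is locally split by a flat basis $(e_a)$. The functions $u(e_a)$ are then harmonic \cite{BDM24}.
\end{enumerate}
\end{theorem}

The existence proof in \cite[Thm.~2.2]{KS93} applies without change to sections of a flat bundle, and the other assertions are local. Part (3) extends the regularity theorem of \cite{GrS92} to buildings that need not be locally finite. Recall that a closed set of zero length is removable for Lipschitz subharmonic functions and for bounded holomorphic functions.

\begin{definition}
A filtration $u$ of a local system is \emph{harmonic} if it is locally Lipschitz, and $u(v)$ and $u^*(\xi)$ are subharmonic for all nonzero flat local sections $v$ of $V$ and $\xi$ of $V^*$.
\end{definition}

\begin{lemma}\label{l:harm}
\begin{enumerate}
\item Minimizers are harmonic. Conversely, a filtration on $\Omega$ which is harmonic in the interior and Lipschitz on $\partial\Omega$ is a minimizer.
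\item If $u$ and $u'$ are harmonic, then $\delta(u,u')$ is subharmonic.
\item On a punctured disc with scalar monodromy, a harmonic filtration with bounded heights extends to a harmonic map from the whole disc to the building.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $u'$ be a minimizer. Where it is locally split, $u'(v)$ and $u'^*(\xi)$ are maxima of harmonic functions. The remaining set is removable, so $u'$ is harmonic.

If $u$ is harmonic, the same reasoning and \eqref{e:delta} show that $\delta(u,u')$ and $\delta(u^*,u'^*)=\delta(u',u)$ are subharmonic. Hence $u=u'$ when their boundary values agree. This proves (1), and (2) follows. For (3), scalars act trivially on the building, so we may compare $u$ with a minimizer on the whole disc. The puncture does not affect the maximum principle for bounded subharmonic functions.
\end{proof}

\subsection{Spectral covers}\label{ss:spectral}

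From here to the end of Section \ref{s:cells}, assume that $r=1$. Choose real numbers $\beta_{ij}$, very general subject to $\sum\mu_{ij}\beta_{ij}=0$. Since $r=1$, for integers $m_{ij}$ we have
\begin{equation}\label{e:beta}
\sum m_{ij}\beta_{ij}=0\iff(m_{ij})\in\Z\cdot(\mu_{ij}).
\end{equation}
In particular the $\beta_{ij}$ are distinct for fixed $i$. Near $q_i$, let $u_0$ be the direct sum of the filtrations of the $V_{ij}$ with the single height $\beta_{ij}t$. A filtration $u$ is \emph{tame} if $|u-u_0|$ is bounded near $\sigma$.

Let $u$ be tame and harmonic. For $t\gg0$ the gaps between the heights of $u_0$ exceed $2|u-u_0|$, so the flag of $u$ refines that of $u_0$. Thus $u$ is the direct sum of its restrictions to the $V_{ij}$, which we call its \emph{blocks}. By Lemma \ref{l:harm}(3), each $u|_{V_{ij}}-\beta_{ij}t$ extends harmonically across $q_i$.

The local functions $\psi_a=u(e_a)$ of Theorem \ref{t:analysis}(3) are the \emph{sheets} of $u$. Up to order, they are determined by the heights. The coefficients of $\prod_a(y-\partial\psi_a)$ are holomorphic and locally bounded, so they extend across the exceptional set. That set does not locally disconnect the surface. Hence the sheets continue across it, away from a discrete set of branch points.

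Applying this also to the blocks, we obtain a finite branched cover $\pi:S\to\Sigma$ whose general points are the germs of sheets. It carries a single-valued harmonic function $\psi$, with logarithmic poles over $\sigma$. We call $S$ the \emph{spectral cover}. The same construction applies to filtrations defined outside a disc.

\begin{lemma}\label{l:connected}
Let $u$ be tame and harmonic on all of $\Sigma\setminus\sigma$. Then $S$ is connected of degree $n$, and no two sheets differ by a constant.
\end{lemma}

\begin{proof}
Suppose that a component of $S$ has $m_{ij}\le\mu_{ij}$ sheets in the block $V_{ij}$. Green's formula for $\psi$ gives $\sum m_{ij}\beta_{ij}=0$, so $m_{ij}=\mu_{ij}$ by \eqref{e:beta}. If two sheets differed by $c\neq0$, analytic continuation would make the finite set of sheets stable under adding $c$.
\end{proof}

\section{Cell decomposition of character varieties}\label{s:cells}

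\subsection{The harmonic filtration of a local system}

Fix a harmonic function $\Phi$ on $\Sigma\setminus\sigma$ such that $\Phi-\sum_j\mu_{ij}\beta_{ij}t$ is bounded near each $q_i$. It exists because $\sum\mu_{ij}\beta_{ij}=0$.

\begin{proposition}[Closed problem]\label{p:closed}
Every $V\in\M$ has a unique tame harmonic filtration whose heights sum to $\Phi$.
\end{proposition}

\begin{proof}
\emph{Uniqueness.} Let $u,u'$ be two such filtrations. The function $\delta(u,u')$ is bounded and subharmonic on $\Sigma\setminus\sigma$, so it is a constant $c$. On a small disc where each has distinct heights, both are split by one flat basis. By \eqref{e:delta}, some sheet of $u$ equals a sheet of $u'$ plus $c$. By Lemma \ref{l:connected}, all the heights of $u$ are those of $u'$ plus $c$, so $c=0$. By symmetry $u=u'$. This argument is valid after any extension of the coefficient field.

\emph{Limits.} Fix a nonprincipal ultrafilter on $\mathbb N$, and let $K$ be the corresponding ultrapower of $\C$. Suppose that $u_T$ is a harmonic filtration of $V$ on $\Sigma_T$, for $T\in\mathbb N$, with locally uniformly bounded heights. Then
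\[
u\big((v_T)_T\big)=\lim u_T(v_T)
\]
defines a filtration of $V\otimes K$ on $\Sigma\setminus\sigma$. At each point it is split by a sequence of splitting bases, so its dual is the limit of the duals. By Theorem \ref{t:analysis}(2) the limits are locally uniform and locally Lipschitz. Hence $u$ is harmonic.

\emph{Existence.} Add to $u_0$ a bounded harmonic function near each puncture, so that its heights sum to $\Phi$. Let $u_T$ be the minimizer on $\Sigma_T$ with boundary values $u_0$. The sum of its heights is harmonic, hence equal to $\Phi$. Let $c_T$ be the largest absolute value of a height of $u_T$ on $\Sigma_0$. The maximum principle on the annuli $0\le t\le T$ gives
\begin{equation}\label{e:neck}
|u_T-u_0|\le c_T+O(1).
\end{equation}

Suppose that $\lim c_T=\infty$. The limit of $u_T/c_T$ is then harmonic, with bounded heights which sum to zero and are not all zero. For each $a$, the sum of the $a$ largest heights is subharmonic, hence constant. So the heights are constant and not all equal, and $V\otimes K$ is reducible. This is impossible, because $V$ is absolutely irreducible.

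Thus $c_T$ is bounded along the ultrafilter. By \eqref{e:neck}, the limit of the $u_T$ is a tame harmonic filtration of $V\otimes K$. By uniqueness it is fixed by $\mathrm{Aut}(K/\C)$. Since $K$ is algebraically closed, its subspaces are defined over $\C$.
\end{proof}

For the perturbation we need a second problem. Let $D\subset\Sigma\setminus\sigma$ be a closed disc. Let $\Fl\to\M$ be the projective morphism whose fibre over $V$ consists of the flat full flags $F$ of $V|_D$. Let $\varphi=(\varphi_1<\dots<\varphi_n)\in C^2(\partial D)^n$.

\begin{proposition}[Dirichlet problem]\label{p:dirichlet}
For $(V,F)\in\Fl$, there is a unique tame filtration on $\Sigma\setminus(\sigma\cup\operatorname{int}D)$ which is harmonic in the interior and has flag $F$ and heights $\varphi$ on $\partial D$. The solutions for $\varphi$ and $\varphi'$ satisfy $|u-u'|\le\sup|\varphi-\varphi'|$.
\end{proposition}

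\begin{proof}
Uniqueness and the estimate follow from Lemma \ref{l:harm}(2). For existence, let $\bar u$ solve the closed problem. Let $u_T$ be the minimizer on $\Sigma_T\setminus\operatorname{int}D$ with the given values on $\partial D$ and the values $\bar u$ on $\partial\Sigma_T$. Then $|u_T-\bar u|\le C$, with $C$ independent of $T$. For $T'>T$, the function $|u_T-u_{T'}|$ is therefore at most $2C$ times the harmonic measure of $\partial\Sigma_T$. This tends to zero locally uniformly, so the $u_T$ converge to a solution.
\end{proof}

\subsection{Decomposition by fronts}

Consider either the closed problem, with $X=\M$, or the Dirichlet problem for a fixed $\varphi$, with $X=\Fl$. The \emph{front} of a point of $X$ is the tuple $f=(f_1\le\dots\le f_n)$ of height functions of its solution. Let $Z_f\subset X$ be the set of points with front $f$.

In both problems the $n$ sheets are distinct germs; for the Dirichlet problem, this is so because they are distinct near $\partial D$. Hence the \emph{walls}, where two heights agree, form a finite subanalytic graph. Near $\sigma$ one sees this block by block.

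Let $\overline Z_f$ be the set of points of $X$ equipped with a tame filtration of heights $f$, \emph{not necessarily harmonic}, and with flag $F$ on $\partial D$ in the Dirichlet case. Such a filtration consists of a local subsystem of rank $a$ on each component of $\{f_a<f_{a+1}\}$, for each $a$. These subsystems must be nested, and some of them are prescribed near $\sigma$ and $\partial D$. All these conditions are closed. So $\overline Z_f$ is a variety, projective over $X$. Let $\widetilde Z_f\subset\overline Z_f$ be the locus where the filtration is harmonic.

\begin{proposition}\label{p:fronts}
Only finitely many fronts occur. In a suitable order, the $Z_f$ form an admissible decomposition of $X$ into locally closed subvarieties. The subset $\widetilde Z_f$ is open in $\overline Z_f$, and $\widetilde Z_f\to Z_f$ is a proper bijection.
\end{proposition}

\begin{proof}
\emph{Openness.} Outside a finite set, the walls form a smooth curve, along which any two sheets that meet have different differentials. Crossing this curve reverses the order of each group of sheets that meet. The flags on the two sides are split by a common basis. The filtration is harmonic there exactly when their relative position is this reversal. Among flags refining the flag on the wall, that is the open position. The finite set is removable, so $\widetilde Z_f$ is open. Its image $Z_f$ is constructible.

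\emph{Finiteness.} An automorphism of the field $\C$ fixing the $\lambda_{ij}$ carries harmonic filtrations to harmonic filtrations with the same heights. These automorphisms have countably many orbits on $X$, so countably many fronts occur. A partition of a complex variety into countably many constructible sets is finite.

\emph{Energy.} For a filtration $u$ with heights $f_a$, put
\[
E_T(u)=(\text{energy of $u$ on its domain in $\Sigma_T$})-\frac1T\int_{\partial\Sigma_T}\sum_af_a^2\,d\theta .
\]
For $u\in\overline Z_f$, the energy density off the walls is $\sum|\nabla f_a|^2$, so $E_T(u)$ depends only on $f$. Near a puncture write $f_a=\beta_at+h_a$, where $\beta_a$ is the appropriate $\beta_{ij}$. Whenever the $h_a$ are bounded, expanding the squares gives
\begin{equation}\label{e:energy}
E_{T'}-E_T=\int_{T\le t\le T'}\sum_a|\nabla h_a|^2+O(1/T).
\end{equation}
For a front, $h_a$ is Lipschitz in $z$. Hence $E(f)=\lim E_T$ exists.

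Let $u\in\overline Z_f\setminus\widetilde Z_f$, and let $u'$, with front $f'$, be the solution at the same point of $X$. We claim that $E(f')<E(f)$. Since $u$ is not harmonic, we can lower its energy by some $\varepsilon>0$ by changing it on a disc. Keep the resulting filtration on $\Sigma_T$. On $T\le t\le2T$, multiply the bounded part $u-\beta_{ij}t$ of each block by $2-t/T$. On $2T\le t\le3T$, use the bounded parts of $u'$, multiplied by $t/T-2$. This produces a competitor for the minimizer $u'$ on $\Sigma_{3T}$. By \eqref{e:energy},
\[
E_{3T}(u')\le E_T(u)-\varepsilon+O(1/T),
\]
which proves the claim.

Order the fronts by increasing $E$, breaking ties arbitrarily. By the claim, each initial union of the $Z_f$ is the union of the images of the corresponding $\overline Z_f$, so it is closed. Also the preimage of $Z_f$ in $\overline Z_f$ is $\widetilde Z_f$. Thus $\widetilde Z_f\to Z_f$ is proper, and it is bijective by uniqueness.
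\end{proof}

\subsection{Generic fronts}

\begin{definition}
A front of the Dirichlet problem is \emph{generic} if the following hold.
\begin{enumerate}
\item The spectral cover is unramified over $\sigma$, and has one simple ramification point over each branch point. In a coordinate $\zeta$ there, with $\zeta^2$ a coordinate on $\Sigma$,
\[
\psi=\operatorname{Re}(c_0+c_2\zeta^2+c_3\zeta^3+\cdots),\qquad c_3\ne0.
\]
No other point of the same fibre has the same height.
\item Over an unbranched point outside $\sigma$, sheets with equal values have different differentials.
\item Within each block $V_{ij}$, the functions $\psi_a-\beta_{ij}t$ have distinct values at $q_i$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{l:sard}
For a dense set of $\varphi$, every front of the Dirichlet problem is generic.
\end{lemma}

\begin{proof}
Consider branched covers of $\Sigma\setminus\operatorname{int}D$ of degree $n$, trivialized over $\partial D$, with the points over each $q_i$ assigned to blocks. They form countably many smooth families. A family with $m$ branch points outside $\sigma$ has real dimension $2m$.

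On such a cover there is a unique harmonic function $\psi$ with the prescribed poles and the boundary values $\varphi$. It depends smoothly on the cover and affinely on $\varphi$. Every component of the cover has nonempty boundary, so holomorphic functions on a neighbourhood of the cover realize arbitrary jets at finitely many points. Hence, by varying $\varphi$, we can change finitely many interior jets of $\psi$ by arbitrary harmonic jets.

Suppose that $\psi$ comes from a front. The sheets are locally Lipschitz, after removing their poles. So at a ramification point of index $e$, the coefficients of $\zeta,\dots,\zeta^{e-1}$ vanish. These are $2\sum(e-1)\ge2m$ real equations, with equality only if the ramification is as in (1). In the case of equality, the remaining ways to violate the definition are these:
\begin{itemize}
\item $c_3=0$, which adds two equations;
\item a coincidence of values in (1) or (3), which adds one equation;
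\item a failure of (2), which adds three equations and two parameters.
\end{itemize}
So in each case we have a parameter manifold $P$ and a smooth map $\Psi:P\times C^2(\partial D)^n\to\R^N$, with $N>\dim P$, which is affine and surjective in $\varphi$. A bad $\varphi$ satisfies $\Psi(p,\varphi)=0$ for some $p$.

Cover $P$ by countably many compact sets $P_0$, so small that the linear part of $\Psi(p,\cdot)$ is invertible on one $N$-dimensional subspace $L$ for all $p$ near $P_0$. The $\varphi$ which are bad for some $p\in P_0$ form a closed set. It meets each translate of $L$ in a smooth image of $P_0$, so it has empty interior. Baire's theorem completes the proof.
\end{proof}

\begin{lemma}\label{l:normal}
Let $f$ be generic, and let $(V,u)\in\widetilde Z_f$. Near each point of $\Sigma\setminus\operatorname{int}D$, the pair $(V,u)$ is a direct sum of summands of rank one, together with one summand of rank two at a branch point. The latter is given by three distinct lines, one in each of three sectors.

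In particular, any two members of $\widetilde Z_f$ are locally isomorphic, also near $\sigma$. The same normal form holds for points of $\widetilde Z_f$ with values in $\C[[\tau]]$.
\end{lemma}

\begin{proof}
Near a puncture each block carries a constant full flag, by (3), and we split it. Near another point $x$, the flag of $u$ refines that of $u_x$. After splitting the latter, we may assume that all heights at $x$ are equal.

Suppose that the sheets in question are unramified. By (2), any two of them meet along a smooth curve through $x$. Choose two opposite directions tangent to none of these curves. Along either half of a small circle joining these directions, each pair of sheets is exchanged exactly once. So the successive relative positions of the flags multiply to the longest permutation, and their lengths add. The flags in the two directions are therefore opposite, and all the others lie in the apartment they determine. This gives the splitting.

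At a ramification point the rank is two, and $c_3\neq0$ gives three walls. The lines on the two sides of a wall are distinct, and $GL_2$ is transitive on triples of distinct lines.

Over $\C[[\tau]]$ the same constructions work. Flags that are opposite modulo $\tau$ are opposite, and three lines that are distinct modulo $\tau$ can be put in standard form.
\end{proof}

We now refine a piece $Z_f\subset\M$ of the closed problem. By Lemma \ref{l:connected}, we can choose closed coordinate discs $D\subset\operatorname{int}D'$ such that the $f_a$ have distinct values and distinct differentials on a neighbourhood of $D'$. For $V\in Z_f$, let $F_V$ be the flag of its harmonic filtration on $D'$. Put
\[
Z'_f=\{(V,F_V):V\in Z_f\}\subset\Fl,\qquad\varphi_0=f|_{\partial D}.
\]

\begin{lemma}\label{l:refine}
The set $Z'_f$ is locally closed, and $Z'_f\to Z_f$ is a proper bijection. For a suitable $\varphi$, the set $Z'_f$ is a union of pieces $Z_{f'}$ of the Dirichlet problem, each with the following properties.
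\begin{enumerate}
\item The front $f'$ is generic, and its spectral cover is connected.
\item The $f'_a$ can be modified in the interior of $D'$ and extended over $D$, so as to be subanalytic $C^1$ functions with distinct values and distinct differentials on $D'$.
\end{enumerate}
\end{lemma}

\begin{proof}
A solution for $\varphi_0$ whose front is the restriction of $f$ extends harmonically over $D$, with constant flag and heights $f$. Hence $Z'_f$ is one piece of the Dirichlet problem for $\varphi_0$. The proper bijection $\widetilde Z_f\to Z_f$ factors through a surjection onto $Z'_f$. This proves the first assertion.

Since $\varphi_0$ has finitely many fronts, there is $\varepsilon>0$ such that none of them other than $f$ is within $2\varepsilon$ of $f$. Choose $\varphi$ as in Lemma \ref{l:sard}, within $\varepsilon$ of $\varphi_0$. By Proposition \ref{p:dirichlet}, two points of $\Fl$ with the same front for $\varphi$ have fronts for $\varphi_0$ within $2\varepsilon$ of each other. So $Z'_f$ is a union of pieces $Z_{f'}$, and $|f'-f|\le\varepsilon$ for each of them.

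For small $\varepsilon$ the $f'_a$ are distinct, hence harmonic, near $D'\setminus D$. They are therefore $C^1$-close to the $f_a$ on compact subsets of $D'\setminus D$. For (2), take $f_a+\chi(f'_a-f_a)$, where $\chi$ is a fixed semialgebraic $C^1$ function equal to $0$ near $D$ and to $1$ near $\partial D'$.

Finally, $f_a$ has zero flux through $\partial D'$, so $f'_a$ has small flux. For a component of the spectral cover, the number $\sum m_{ij}\beta_{ij}$ in the proof of Lemma \ref{l:connected} is thus small. It lies in a finite set, so it vanishes once $\varepsilon$ is small enough. Connectedness follows from \eqref{e:beta}.
\end{proof}

\subsection{The cells}

Fix $f'$ as in Lemma \ref{l:refine}, and fix a member $(V,u)$ of $\widetilde Z_{f'}$. Extend $u$ over $D'$ with constant flag and with the heights in Lemma \ref{l:refine}(2). Extend the spectral cover trivially over $D$. We obtain $\pi:S\to\Sigma$, with $S$ closed and connected. Let $h$ be the genus of $S$.

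Let $\cE$ be the direct image of $\mathcal End(V)$ on $\Sigma$. For a local section $\phi$, define
\[
\deg_x\phi=\max_{v\ne0}\big(u_x(\phi v)-u_x(v)\big).
\]
In a splitting basis,
\begin{equation}\label{e:deg}
\deg\phi=\max\{\psi_a-\psi_{a'}:\phi_{aa'}\ne0\}.
\end{equation}
Thus $\deg$ is a filtration of $\mathcal End(V)$, self-dual under the trace pairing. A germ of $\cE$ at $q_i$ is block diagonal, so the logarithmic terms cancel in \eqref{e:deg} and its degree extends continuously to $q_i$.

\begin{lemma}[Maximum principle]\label{l:mp}
For a nonzero local section $\phi$ of $\cE$, the function $\deg\phi$ has no local maximum with nonzero value.
\end{lemma}

\begin{proof}
In $D'$, such a maximum would be a critical point of some $\psi_a-\psi_{a'}$ with $a\ne a'$. Outside $D'$, the function $\deg\phi$ is subharmonic by \eqref{e:deg}, so it would be locally constant. Two distinct sheets would then differ by a constant. Analytic continuation to $\partial D'$ contradicts Lemma \ref{l:refine}(2).
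\end{proof}

Let $\cA\subset\cE$ be the sheaf of algebras defined by $\deg\phi\le0$. For $s\ge0$, let $\cN_s\subset\cA$ be the two-sided ideal defined by $\deg\phi<-s$. These sheaves are constructible, and
\begin{equation}\label{e:ideals}
\cN_s\cN_{s'}\subset\cN_{s+s'},\qquad\cN_0=\bigcup_{s>0}\cN_s,\qquad\cA/\cN_0=\pi_*\C_S.
\end{equation}
The last identity follows from Lemma \ref{l:normal}. Indeed, two unramified sheets which meet at a point cross there, and an endomorphism of a plane preserving three distinct lines is scalar.

By a \emph{twist} of a quotient of ideals we mean a sheaf obtained by regluing it through conjugations by local units of $\cA$. Such conjugations preserve $\deg$.

\begin{lemma}\label{l:vanish}
\begin{enumerate}
\item For $0<s<s'$, every twist $\cI$ of $\cN_s/\cN_{s'}$ satisfies $H^0(\Sigma,\cI)=H^2(\Sigma,\cI)=0$.
\item For $s\gg0$, the ideal $\cN_s$ has a finite filtration by ideals, whose successive quotients have square zero and have only acyclic twists.
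\item $H^0(\Sigma,\cE/\cA)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Close to a puncture the off-diagonal blocks have degrees tending to $\pm\infty$. They do not contribute to $\cI$, and we discard them there.

A nonzero section of $\cI$ has nonempty compact support. On the support, the degree of a local representative $\phi$ is well defined and continuous, with values in $[-s',-s)$. Off the support it is less than $-s'$. A maximum on the support thus contradicts Lemma \ref{l:mp}.

By Verdier duality, $H^2(\Sigma,\cI)^*=\Hom(\cI,\C_\Sigma)$. Suppose that $\lambda$ is a nonzero element; locally it is a homomorphism $\cN_s\to\C$. Let $\nu(x)$ be the least degree at $x$ of a germ not killed by $\lambda$, and put $\nu(x)=-s$ if there is none.

Fix $x$ and a number $c<-s$. By continuity of $u$, there is a disc around $x$ such that every germ of degree at most $c$ at a point of the disc is a section of $\cN_s$ over the whole disc. Extend $\lambda_x$ to a functional $\operatorname{tr}(\phi\,\cdot)$ on $\cE_x$. Self-duality of $\deg$ gives
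\[
\min(\nu,c)=\min(-\deg\phi,c)
\]
on the disc. Hence $\nu$ is continuous. Its minimum is less than $-s$. Taking $x$ to be a minimum point and $\nu(x)<c<-s$, we find a positive local maximum of $\deg\phi$. This contradicts Lemma \ref{l:mp}.

(2) For large $s$, the sheaf $\cN_s$ lives on small punctured discs around $\sigma$, where $\cA$ consists of triangular matrices. Filter it by the ideals $\cN_s\cap\cN_0^l$, for $l\ge1$. Each quotient is a sum of rank one local systems on open punctured discs, extended by zero. Their monodromies are ratios $\lambda_{ij}/\lambda_{ij'}\ne1$, so they are acyclic. Conjugation acts through $\pi_*\C^\times$, which is constant on the unpunctured discs. So twisting does not change these monodromies.

(3) A section defines the continuous function $\max(\deg\phi,0)$ on $\Sigma$. By Lemma \ref{l:mp} this function vanishes.
\end{proof}

For $s>0$, it follows that $\cN_s$ has cohomology only in degree one, and that the groups $H^1(\cN_s)$ form an increasing family as $s$ decreases. Their union is the finite-dimensional space $H^1(\cN_0)$. So there is $s_0>0$ such that
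\begin{equation}\label{e:b}
\dim H^1(\cN_s)=b:=-\chi(\Sigma,\cN_0)\qquad(0<s\le s_0).
\end{equation}

\begin{lemma}\label{l:dim}
$2h+2b=d$.
\end{lemma}

\begin{proof}
Let $m$ be the number of branch points, so that $2h-2=n(2g-2)+m$. At $x\notin\sigma$, the stalk of $\cN_0$ has dimension $\binom n2$ minus the number of pairs of equal heights. At $q_i$ it has dimension $\sum_j\binom{\mu_{ij}}2$.

The unordered pairs of sheets of equal height form a compact graph over $\Sigma$. By genericity it is a $1$-manifold except for $m$ trivalent vertices, so its Euler characteristic is $-m/2$. Integrating the dimensions of the stalks gives
\[
2b=(n^2-n)(2g-2)-m+\sum_i\Big(n^2-\sum_j\mu_{ij}^2\Big).
\]
Now compare with \eqref{e:dim}.
\end{proof}

Let $\cJ\subset\cN_0$ be a two-sided ideal, and let $R$ be a commutative $\C$-algebra. By \eqref{e:ideals}, a torsor on $\Sigma$ under $((\cA/\cJ)\otimes R)^\times$ induces an $R^\times$-torsor on $S$. A \emph{rigidification} is a trivialization of the latter at a fixed point of $S$. Let $Y_\cJ(R)$ be the groupoid of rigidified torsors.

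\begin{proposition}\label{p:tower}
For $\cJ=0$, this functor is represented by a variety $Y\cong(\C^\times)^{2h}\times\C^b$.
\end{proposition}

\begin{proof}
On a compact Hausdorff space, torsors commute with filtered colimits of sheaves of groups. In particular we may assume that $R$ is finitely generated.

\emph{Step 1: lifting.} Let $\cJ'\subset\cJ$ be either $\cN_{s'}\subset\cN_s$, with $0<s<s'\le2s$, or one step of Lemma \ref{l:vanish}(2). Then $\cJ/\cJ'$ has square zero. An object $P$ of $Y_\cJ(R)$ determines a twist $\cI_P$ of $(\cJ/\cJ')\otimes R$. The obstruction to lifting $P$ to $Y_{\cJ'}$ lies in $H^2(\cI_P)$. When it vanishes, the lifts form a torsor under $H^1(\cI_P)$, and their automorphism groups are $H^0(\cI_P)$.

A triangulation represents $R\Gamma(\Sigma,\cI_P)$ by a finite complex of finite free $R$-modules, compatibly with base change. By Lemma \ref{l:vanish}, its fibres at closed points have cohomology only in degree one. Hence $H^0$ and $H^2$ vanish, and $H^1$ is projective of rank $-\chi(\cJ/\cJ')$ and commutes with base change.

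Suppose that $Y_\cJ$ is an affine variety. Choosing a lift of its universal object identifies $Y_{\cJ'}$ with the total space of a vector bundle of that rank over $Y_\cJ$.

\emph{Step 2: the base.} For $0<s<s'\le s_0$ the ranks are zero, by \eqref{e:b}. So $Y_{\cN_{s'}}(R)\to Y_{\cN_s}(R)$ is an equivalence. Passing to the colimit as $s\to0$ and using \eqref{e:ideals}, we get
\[
Y_{\cN_{s_0}}\cong Y_{\cN_0}=\Hom(\pi_1S,\mathbb G_m)\cong(\C^\times)^{2h}.
\]

\emph{Step 3: the tower.} Finitely many of the steps above lead from $\cN_{s_0}$ to $0$, and their ranks add up to $b$. Every algebraic vector bundle on a product of a torus and an affine space is trivial \cite{Swa78}. So each step multiplies the variety by an affine space.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:cells}]
Decompose $\M$ by the closed problem, and refine each piece by Lemma \ref{l:refine}. The maps $Z'_f\to Z_f$ are homeomorphisms. By Proposition \ref{p:fronts}, the images in $\M$ of the sets $Z_{f'}$, ordered lexicographically, form an admissible decomposition. Let $Z$ be one of these images. The map $\widetilde Z_{f'}\to Z$ is a proper bijection.

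The sheaf $\cA^\times$ is the sheaf of automorphisms of $(V,u)$. Twisting $(V,u)$ by the universal torsor therefore gives a morphism $Y\to\widetilde Z_{f'}$. By Lemma \ref{l:normal}, it is bijective and every $\C[[\tau]]$-point lifts. So it is proper, and $Y\to Z$ is a proper bijection.

Any point of $Y$ may serve as the model $(V,u)$. The tangent map of $Y\to\M$ at that point is given by
\[
H^1(\Sigma,\cA)\longrightarrow H^1(\Sigma,\cE)\hookrightarrow H^1(\Sigma\setminus\sigma,\mathcal End(V)).
\]
It is injective by Lemma \ref{l:vanish}(3). A proper morphism which is injective on points and on tangent vectors is a closed immersion. Thus $Z\cong Y\cong(\C^\times)^{d-2b}\times\C^b$, by Proposition \ref{p:tower} and Lemma \ref{l:dim}.
\end{proof}

\section{Dual boundary complexes of character varieties}\label{s:dual}

\subsection{Preliminaries}\label{ss:prelim}

Now let $r$ be arbitrary. Choose a simple normal crossing compactification $\overline\M$. Let $\partial^a$ be the disjoint union of the $a$-fold intersections of boundary components, with $\partial^0=\overline\M$. The weight spectral sequence is
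\[
E_1^{a,b}=H^b(\partial^a;\Z)\Longrightarrow H^{a+b}_c(\M;\Z),\qquad H^{a,b}_{W,c}(\M;\Z):=E_2^{a,b}.
\]
From $E_2$ on, it is independent of the compactification and covariant for open immersions \cite{GS96}. Rationally it degenerates at $E_2$. We have $E_2^{a,0}=\widetilde H^{a-1}(\DD\M;\Z)$, and $\cl$ is the edge map for $a=d$.

Since $\M$ is smooth and affine, $H^d_c(\M;\Z)=H_d(\M;\Z)$ is torsion-free. The image of $\cl$ is generated by the \emph{corner tori} $\{|z_1|=\dots=|z_d|=\varepsilon\}$ at the points of $\partial^d$. It has rank one, by Mellit's curious hard Lefschetz theorem \cite[Thm.~1.5.3]{Mel}, which identifies $\Gr^W_0H^d_c(\M;\Q)$ with $H^{2d}_c(\M;\Q)$.

\begin{lemma}\label{l:primitive}
Suppose that $\M$ has an admissible decomposition into stable cells, with open cell $U$. Then the generator of $H^d_c(U;\Z)$ is primitive in $H^d_c(\M;\Z)$.
\end{lemma}

\begin{proof}
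Each stable cell has $H^i_c=0$ for $i<d$, and $H^d_c=\Z$. By induction on the cells, $H^{d-1}_c(\M\setminus U)=0$ and $H^d_c(\M\setminus U)$ is torsion-free. So $H^d_c(U)\to H^d_c(\M)$ is injective with torsion-free cokernel.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:sphere}(1)]
In Theorem \ref{t:cells}, every cell except the open torus $U$ has a factor $\C$, so its dual boundary complex is contractible. Removing such cells in an admissible order does not change the homotopy type of the dual boundary complex \cite[Prop.~2.6]{Sim16}. Hence $\DD\M\sim\DD U\sim S^{d-1}$. The image of $\cl$ is then cyclic. By covariance it contains the primitive class of Lemma \ref{l:primitive}.
\end{proof}

\subsection{Divisibility of the boundary class}

Assume that $r>1$ and $d=2N>2$. Dividing $n$ and the $\mu_{ij}$ by $r$ in \eqref{e:dim} shows that
\begin{equation}\label{e:cong}
N\equiv1\pmod{r^2}.
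\end{equation}

A choice of logarithms $\lambda_{ij}=\exp(2\pi\sqrt{-1}\,\alpha_{ij})$ extends the universal local system to a topological vector bundle $\mathbb V$ on $M_B\times\Sigma$. Its degree on $\Sigma$ is $\ell=\pm\sum\mu_{ij}\alpha_{ij}$. This is prime to $r$: for a common prime factor $p$, the integers $\mu_{ij}/p$ would violate genericity. Choose integers with
\[
c\,\ell+\sum c_{ij}\mu_{ij}=1.
\]

For a bundle $\bE$ on $\M\times\Sigma$, let $\kappa_0\in K^0(\M)$ and $\kappa_\gamma\in K^1(\M)$, for $\gamma\in H_1(\Sigma;\Z)$, be the K\"unneth components with Chern characters $\int_\Sigma\ch\bE$ and $\int_\gamma\ch\bE$. The Chern class of degree $2j+1$ of an element of $K^1$ is, up to sign, $j!$ times the component of that degree of its Chern character. The following is proved in Appendix \ref{s:app}.

\begin{proposition}\label{p:gen}
For suitable logarithms, there is a topological vector bundle $\bE$ on $\M\times\Sigma$, with decompositions $\bE|_{q_i}=\bigoplus_j\bE_{ij}$, such that:
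\begin{enumerate}
\item its pullback to $M_B\times\Sigma$ is $\mathbb V$, with its eigenspace decompositions, tensored with a line bundle from $M_B$;
\item the rank one class $\kappa=c\,\kappa_0+\sum c_{ij}\bE_{ij}$ has vanishing first Chern class;
\item the Chern classes of $\kappa_0$, the $\kappa_\gamma$ and the $\bE_{ij}$ generate the ring $H^*(\M;\Z)$.
\end{enumerate}
\end{proposition}

Consider the ring homomorphism
\[
\rho:H^*(\M;\Q)\longrightarrow\Lambda:=\bigoplus_i\Gr^W_{2i}H^i(\M;\Q).
\]

\begin{lemma}\label{l:top}
There are $w\in\Lambda^2$ and $\epsilon_\gamma\in\Lambda^1$ such that
\[
\rho(\ch\bE_{ij})=\mu_{ij}e^{-w},\qquad\rho(\ch\kappa_\gamma)=\epsilon_\gamma e^{-w},\qquad\rho(\ch\kappa)=(1+w)e^{-w}.
\]
For each $\gamma$ there is a derivation $\iota$ of $\Lambda$, of degree $-1$, with $\iota w=\pm c\,\epsilon_\gamma$ and $\iota\epsilon_{\gamma'}\in n\Z$ for all $\gamma'$.
\end{lemma}

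\begin{proof}
Let $y$ be $1/n$ times the first Chern class of $\bE|_{q_1}$. The frames $x_i$ trivialize the eigenbundles of $\mathbb V$. So $e^{-y}\ch\bE$ pulls back to $\ch\mathbb V$, and $e^{-y}\ch\bE_{ij}$ pulls back to $\mu_{ij}$.

The frames also let us glue the universal local system on $\Sigma_0$ to a fixed one on a second copy of $\Sigma_0$. This gives an algebraic family of local systems on a closed surface, parametrized by $M_B$. By Shende's theorem \cite{She17}, the K\"unneth components of $\ch_m$ of such a family lie in $W_{2m}$. Both this family and $\mathbb V$ are constant outside $\Sigma_0$, so the same holds for $\ch_m\mathbb V$. Its components have degrees $2m$, $2m-1$ and $2m-2$. They can have top weight only for $m=0$, $m\le1$ and $m\le2$ respectively.

Pullback along $M_B\to\M$ is injective on logarithmic forms. So its kernel in $H^i$ is a mixed Hodge structure with $F^i=0$, and pullback is injective on $\Lambda$. Therefore
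\[
\rho(e^{-y}\ch\bE)=n+\eta+(\ell+\omega)[\mathrm{pt}],\qquad\eta\in\Lambda^1\otimes H^1(\Sigma),\quad\omega\in\Lambda^2.
\]
Put $\epsilon_\gamma=\int_\gamma\eta$ and $w=c\,\omega$. Then $\rho(\ch\kappa)=e^{\rho(y)}(1+w)$, and Proposition \ref{p:gen}(2) gives $\rho(y)=-w$.

A class $v\in H^1(\Sigma;\Z)$ defines an action of $\C^\times$ on $\M$, by tensoring with rank one local systems. Pulling back along the action and integrating over the circle gives a derivation $\iota$. It lowers weights by two, so it descends to $\Lambda$. The action multiplies $e^{-y}\ch\bE$ by $1+\vartheta v$, where $\vartheta$ generates $H^1(\C^\times;\Z)$. Hence $\iota\eta=\pm nv$ and $\iota\omega=\pm\int_\Sigma v\eta$. Take $v$ Poincar\'e dual to $\gamma$.
\end{proof}

Write $w^{[j]}=w^j/j!$.

\begin{lemma}\label{l:div}
For every prime $p\mid r$, we have $\rho(H^d(\M;\Z))\subset r\,\Z_{(p)}\,w^{[N]}$.
\end{lemma}

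\begin{proof}
Since $c$ is a unit in $\Z_{(p)}$, we may replace $\kappa_0$ by $\kappa$ in Proposition \ref{p:gen}(3). By Lemma \ref{l:top}, $\rho$ sends the resulting generators to the classes $\pm\epsilon_\gamma w^j$ and to the homogeneous components of
\[
(1-w)^{\mu_{ij}}\qquad\text{and}\qquad G(w)=(1-w)\exp\Big(\frac w{1-w}\Big).
\]

Treat $w$ for a moment as a variable, and let $\Gamma=\bigoplus_j\Z_{(p)}w^{[j]}$. The elements whose derivative lies in the ideal $(r,w)$ of $\Gamma$ form a graded subring. It contains the components above, because $r\mid\mu_{ij}$ and $G'=G\cdot w/(1-w)^2$. Now $w\cdot w^{[N-2]}=(N-1)w^{[N-1]}$, and $r\mid N-1$ by \eqref{e:cong}. So a multiple of $w^{[N]}$ in this subring lies in $r\Z_{(p)}w^{[N]}$. This handles the monomials without odd generators.

Every other monomial of degree $d$ is a $\Z_{(p)}$-multiple of some $\epsilon_{\gamma_1}\cdots\epsilon_{\gamma_{2l}}w^{[N-l]}$ with $l\ge1$. The class $\epsilon_{\gamma_2}\cdots\epsilon_{\gamma_{2l}}w^{[N-l+1]}$ has degree $d+1$, so it vanishes because $\M$ is affine. Apply to it the derivation belonging to $\gamma_1$. This expresses our monomial as $n$ times a $\Z_{(p)}$-combination of similar ones, with $l-1$ in place of $l$. By induction it lies in $n\Z_{(p)}w^{[N]}$, and $r\mid n$.
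\end{proof}

\begin{proposition}\label{p:torus}
Let $\mathbb T=(S^1)^d\to\M$ be a continuous map whose pullback on rational cohomology factors through $\rho$. Then $[\mathbb T]$ is divisible by $r$ in $H_d(\M;\Z)$.
\end{proposition}

\begin{proof}
In a suitable basis of $H^1(\mathbb T;\Z)$,
\[
w|_{\mathbb T}=\sum_{j=1}^Na_j\,x_j\wedge y_j,\qquad a_j\in\Q,\quad a_{j+1}\in a_j\Z.
\]
Chern characters on a torus are integral, and $\ch_2\kappa$ restricts to $-w^{[2]}$. As $N\ge2$, this gives $a_1a_2\in\Z$. Then $a_2^2\in\Z$, so $a_j\in\Z$ for all $j\ge2$. Consequently $\int_{\mathbb T}w^{[N]}=\pm a_1\cdots a_N$ is an integer.

By Lemma \ref{l:div}, every class in $H^d(\M;\Z)$ takes a value divisible by $r$ on $[\mathbb T]$. Since $H_d(\M;\Z)$ is torsion-free, the result follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:sphere}(2)]
The periods of a class in $H^i$ over the coordinate subtori of a corner torus are $i$-fold residues. They vanish on $W_{2i-1}H^i$. So Proposition \ref{p:torus} applies to the corner tori. By Section \ref{ss:prelim}, these generate the image of $\cl$, which is nonzero.
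\end{proof}

\begin{proof}[Proof of Corollary \ref{c:sharp}]
By Theorem \ref{t:cells} we may assume that $r>1$. Suppose that $\M$ has an admissible decomposition into stable cells, with open cell $U$. The stable isomorphism gives a morphism $(\C^\times)^d\to U$ which is a homotopy equivalence. Since $H^i((\C^\times)^d)$ is pure of weight $2i$, Proposition \ref{p:torus} applies to the compact torus. This contradicts Lemma \ref{l:primitive}.

Let $p\mid r$. By Theorem \ref{t:sphere}(2), the cokernel of $\cl$ has $p$-torsion. So some $E_\infty^{a,b}$ has $p$-torsion. If $E_2$ had none, then rational degeneration would force $E_\infty\otimes\Z_{(p)}=E_2\otimes\Z_{(p)}$, a contradiction.
\end{proof}

\subsection{Further directions}

Our cells need not coincide with those of \cite{Su23}, and we do not settle the cancellation problem for those particular strata. We have also not determined the exact index of the image of $\cl$ in its saturation when $r>1$. By \cite[\S1.4]{HS26a}, a suitable corner torus is homologous, up to sign, to a regular Hitchin fibre. That index should therefore be accessible through the multiplicities of the components of the nilpotent cone, which are studied in \cite{HH22}.

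\appendix

\section{Integral generators}\label{s:app}

We prove Proposition \ref{p:gen}, keeping the assumptions $r>1$ and $d>2$. The argument is Markman's, who treated Higgs bundles without punctures \cite{Mar07}. A rational parabolic version appears in \cite{LL24}.

\emph{Step 1: Higgs bundles.} Let $\mathfrak a=\{(\xi_{ij}):\sum\mu_{ij}\xi_{ij}=0\}$, a complex vector space. Let $\cH\to\mathfrak a$ be the moduli space of stable parabolic Higgs bundles of degree $\ell$ and type $(\mu_{ij})$, for generic weights, whose residues act on the graded pieces by the scalars $\xi_{ij}$. It is quasi-projective and smooth over $\mathfrak a$, and its Hitchin map over $\mathfrak a$ is proper \cite{Yok93,Yok95}.

For suitable weights and $\xi$, nonabelian Hodge theory gives a homeomorphism $\M\cong\cH_\xi$ \cite{Sim90,Kon93,BB04}. Here one refines the flags by the eigenspaces of the graded residues and perturbs the weights; by genericity this does not affect stability. The two spaces are the same gauge quotient, so the underlying families of projective bundles, with their decompositions at the punctures, correspond.

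Since $\gcd(\ell,r)=1$, there is a universal family $\bE$ on $\cH\times\Sigma$, with graded pieces $\bE_{ij}$. Twist it by $(\det\kappa)^{-1}$. Then (1) and (2) hold.

\emph{Step 2: changing $\xi$.} Scaling the Higgs field gives a Bia\l ynicki-Birula decomposition of $\cH$. It has an admissible order, and its pieces are affine space bundles $W_F\to F$ over the smooth projective fixed components. Locally on $F$ the action on the fibres is linear, with positive weights. The map to $\mathfrak a$ has weight one and is submersive, so it is linear and surjective on these fibres. Thus $W_F\to F\times\mathfrak a$ is an affine space bundle.

It follows that $W_F$ is transverse to $\cH_\xi$, and that $W_F\cap\cH_\xi\to W_F$ is a homotopy equivalence. By the Gysin sequences, $H^*(\cH;\Z)\to H^*(\cH_\xi;\Z)$ is an isomorphism for every $\xi$. So it suffices to prove (3) for very general $\xi$.

Moreover, for every smooth compactification $\overline\cH$ of $\cH_\xi$, the restriction
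\begin{equation}\label{e:onto}
H^*(\overline\cH;\Z)\longrightarrow H^*(\cH_\xi;\Z)
\end{equation}
is surjective. Indeed, every Borel--Moore class on $W_F\cap\cH_\xi$ comes from $H^*(F;\Z)$. It extends to the closure of that piece, by means of the closure in $\overline\cH\times F$ of the graph of the projection to $F$. Surjectivity follows by induction on the pieces.

\emph{Step 3: sheaves on a surface.} Let $\xi$ be very general. The residues are then semisimple and determine the flags. Let $X$ be the blowup of the ruled surface compactifying $K_\Sigma(\sigma)$ at the points $\xi_{ij}$ over $q_i$, with exceptional curves $e_{ij}$. Let $X^\circ$ be the complement of the section at infinity and of the strict transforms of the fibres over $\sigma$. Its canonical bundle is trivial.

Near $q_i$, the surface $X^\circ$ is the relative spectrum of $\mathcal O_\Sigma[y,\,z^{-1}\prod_j(y-\xi_{ij})]$. So our Higgs bundles are the pure one-dimensional sheaves on $X$ with support in $X^\circ$, whose support class $C$ satisfies $C\cdot e_{ij}=\mu_{ij}$, and whose Euler characteristic is $\chi=\ell+n(1-g)$; compare \cite{DDP18}. By the residue theorem, every subsheaf has support class proportional to $C$. Hence parabolic stability agrees with Gieseker stability for every polarization.

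The integer $\chi$ is prime to $r$, and so is nonzero. Take an integral combination of the $e_{ij}$ of degree $r$ on $C$, and add to it a large multiple of $|\chi|$ times an ample divisor. This gives a polarization whose degree on $C$ is prime to $\chi$. The corresponding moduli space of stable sheaves on $X$ is projective and fine \cite[Ch.~4]{HL10}, and contains $\cH_\xi$ as an open subset. Let $\overline\cH$ resolve the closure of $\cH_\xi$. Let $\mathcal F'$ be a universal sheaf over $\overline\cH$, and let $\mathcal F$ be the one over $\cH_\xi$ that corresponds to $\bE$.

\emph{Step 4: the diagonal.} We use the following result \cite[Lem.~4]{Mar02}. Let $V_0\to V_1\to V_2$ be a complex of vector bundles on a smooth variety. Suppose that the cokernels of the second map and of the dual of the first are line bundles on a smooth subvariety $\Delta$ of even codimension $d$, and that $V_1-V_0-V_2$ has rank $d-2$. Then $[\Delta]$ is the $d$-th Chern class of $V_1-V_0-V_2$.

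Apply this on $\overline\cH\times\cH_\xi$ to the relative complex $R\mathcal Hom_X(\mathcal F',\mathcal F)$. At a pair $(F',F)$ we have $\mathrm{Ext}^2(F',F)=\Hom(F,F')^*$, because $K_X$ is trivial near the support of $F$. A nonzero map between stable sheaves with the same Hilbert polynomial is an isomorphism, and the same holds for fibrewise nonzero maps in families. So both cokernels are line bundles on the diagonal $\Delta$, scheme-theoretically. The rank is $d-2$ because $\dim\mathrm{Ext}^1(F,F)=d$.

The group $K^*(X)$ is free, with unimodular Euler pairing. It is spanned by pullbacks from $\Sigma$, by classes supported on the section at infinity, and by the $\mathcal O_{e_{ij}}$. Pairing $\mathcal F$ with these shows that its K\"unneth components are integral combinations of $\kappa_0$, the $\kappa_\gamma$ and the $\bE_{ij}$. So the class of our complex is a sum of external products, with these classes as second factors.

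Such a sum is pulled back from a product of copies of $\Z\times BU$ and $U$, whose integral cohomology is torsion-free and generated by Chern classes. Therefore
\[
[\Delta]=\sum_ly'_l\times y_l,
\]
with every $y_l$ in the subring described in (3). For $y\in H^*(\overline\cH;\Z)$ we get
\[
y|_{\cH_\xi}=\sum_l\pm\Big(\int_{\overline\cH}y\,y'_l\Big)y_l .
\]
Together with \eqref{e:onto}, this proves (3).\qed

\end{document}
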